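\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\Z}{\mathbb Z}\nc{\Q}{\mathbb Q}\nc{\kk}{\mathbf k}\nc{\one}{\mathbf 1}
\nc{\D}{\mathscr D}\nc{\C}{\mathscr C}\nc{\hC}{\widehat{\mathscr C}}
\nc{\uC}{\widehat{\mathscr C}^{\,\mathrm{un}}}
\nc{\hA}{\widehat{\mathcal A}}\nc{\B}{\mathcal B}\nc{\E}{\mathcal E}
\nc{\T}{\mathcal T}\nc{\Sr}{\mathscr S}\nc{\hK}{\widehat K}
\nc{\hF}{\widehat F}\nc{\tF}{\widetilde F}\nc{\g}{\mathfrak g}
\nc{\al}{\alpha}\nc{\bb}{{\boldsymbol\beta}}\nc{\bg}{{\boldsymbol\gamma}}
\nc{\ot}{\otimes}\nc{\gmod}{\text{-}\mathrm{gmod}}\nc{\W}{\mathsf W}
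\nc{\RH}{\operatorname{RHOM}}\nc{\HOM}{\operatorname{HOM}}
\nc{\EXT}{\operatorname{EXT}}\nc{\Ext}{\operatorname{Ext}}
\nc{\Res}{\operatorname{Res}}\nc{\Ind}{\operatorname{Ind}}
\nc{\ev}{\mathrm{ev}}\nc{\coev}{\mathrm{coev}}\nc{\id}{\mathrm{id}}
\nc{\wt}{\operatorname{wt}}\nc{\Db}{\mathrm D^{\mathrm b}}
\nc{\bnum}{\begin{enumerate}[{\rm(i)}]}
\nc{\bna}{\begin{enumerate}[{\rm(a)}]}
\nc{\ee}{\end{enumerate}}

\title{Duals, bosonic extensions and reflection functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We embed the module category of a quiver Hecke algebra of any finite type into a
rigid abelian monoidal category which categorifies the bosonic extension, and we
construct reflection functors which are autoequivalences of this category and satisfy
the braid relations. No such category exists outside finite type. As an application,
the Hernandez--Leclerc category of any quantum affine algebra carries reflection
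autoequivalences and depends, as a monoidal category, only on its simply-laced root
system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Reflection functors} lift Lusztig's braid symmetries to modules over a quiver
Hecke algebra $R$. Kato \cite{Kato} found them in type ADE by geometric means. For an
arbitrary finite type, Kashiwara, Kim, Oh and Park \cite{Aff} obtained a monoidal
equivalence between localizations of the subcategories
\[
\C_{s_iw_0}=\{M\mid E_iM=0\},\qquad \C^*_{s_iw_0}=\{M\mid E_i^*M=0\}
\]
of $R\gmod$. The same authors \cite{Refl} and Murata \cite{Mu} later removed the
localization and treated all symmetrizable types, and Murata proved the braid relations.

Each of these functors goes from a category depending on $i$ to another one, so the
braid group does not act on any single category. For Grothendieck rings the remedy is
known: the braid group acts by automorphisms $\mathbf T_i$ on the \emph{bosonic
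extension} $\hA$ of $U_q^-(\g)$ (\cite{HL,TN,Br}). In type $A$, functors lifting
$\mathbf T_i$ were defined in \cite{TN} on a localized category of modules of type
$A_\infty$, a model which is special to that type. Qunell \cite{Qu} categorified the
$q$-boson algebras of all types by generators and relations, and derived bases of $\hA$.
As far as we know, a rigid abelian categorification of $\hA$ with its braid symmetries
has not been available in general, nor has a lift of $\mathbf T_i$ to the
Hernandez--Leclerc categories.

\smallskip
We prove the following three results.
\bnum
\item Let $R$ be of \emph{any finite type}, over any field. There is a rigid graded
abelian monoidal category $\hC$, with objects of finite length, which categorifies $\hA$
and contains $R\gmod$ as a Serre subcategory (Theorem~\ref{th:heart}). It has exact
monoidal \emph{autoequivalences}
\[ \Sr_i\colon\hC\xrightarrow{\ \sim\ }\hC\qquad(i\in I) \]
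which categorify $\mathbf T_i$, restrict to equivalences
$\C_{s_iw_0}\simeq\C^*_{s_iw_0}$ inducing the Saito reflection, and satisfy the braid
relations (Theorems~\ref{th:refl} and \ref{th:braid}).
\item For every quantum affine algebra, twisted or not, the Hernandez--Leclerc category
$\C^0_\g$ is monoidally equivalent to the ungraded version of $\hC$ for the associated
simply-laced type (Theorem~\ref{th:HL}). Thus the $\Sr_i$ act on $\C^0_\g$.
\item Finite type is the exact range of (i). For any other symmetrizable Cartan matrix,
$\hA$ has no categorification of this kind (Theorem~\ref{th:nogo}).
\ee

The braid relations in (i) are isomorphisms of functors, and they respect the monoidal
structures up to a bicharacter of the root lattice. We do not determine this bicharacter,
and we do not discuss higher coherence. We compare $\Sr_i$ with the earlier reflection
functors only on simple modules.

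Result (ii) extends Naoi's equivalence \cite{Naoi} from the subcategory attached to a
Q-datum to the whole of $\C^0_\g$. Combined with \cite{FHOO,Nak}, it gives Hernandez's
conjecture on $(q,t)$-characters in all untwisted types (Corollary~\ref{cor:Her}).

\medskip\noindent{\bf Adjoining duals.}
We do not obtain duals by localization. We add them one level at a time, as right adjoint
functors endowed with a lax module structure. Such functors are Tambara modules
(\cite{PS}), and the Yoneda lemma computes the morphisms between them. The commutation
of distant levels comes from inverting mates of crossings, a device familiar from
\cite{Rou,Qu}. The result is a rigid triangulated category, and $\hC$ is the heart of a
t-structure glued in the manner of \cite{BBD,Bez}.

\medskip\noindent{\bf Universal property.}
A monoidal functor from $R\gmod$ to a rigid category extends uniquely to $\hC$ under
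three conditions on the images of the generators (Theorem~\ref{th:univ}). Applied to the
Schur--Weyl datum of \cite{Aff}, transplanted to $\hC$, this yields $\Sr_i$. Applied to
quantum affine Schur--Weyl duality, it yields (ii).

\smallskip
Section~\ref{sec:pre} collects the results that we quote. Sections~\ref{sec:dual} and
\ref{sec:heart} construct $\hC$, and Section~\ref{sec:univ} proves its universal property.
Reflection functors, quantum affine algebras and infinite types are the subjects of
Sections~\ref{sec:refl}, \ref{sec:HL} and \ref{sec:inf}. Section~\ref{sec:ex} gives
examples.

\begin{convention}\hfill
\bnum
\item $\kk$ is a field. A \emph{tensor category} is a $\kk$-linear abelian rigid monoidal
category with simple unit $\one$ and objects of finite length, on which
finite-dimensional graded vector spaces act centrally. The grading shift $q$ may be the
identity. We call the category \emph{graded} if $\HOM(\one,\one)=\kk$, where
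$\HOM(X,Y)=\bigoplus_n\operatorname{Hom}(q^nX,Y)$. Functors are $\kk$-linear and commute
with $q$. Grading shifts are usually omitted.
\item $\D X$ is the right dual, with $\ev\colon X\ot\D X\to\one$ and
$\coev\colon\one\to\D X\ot X$. The \emph{mate} of $r\colon X\ot Y\to Y\ot X$ is the
morphism $Y\ot\D X\to\D X\ot Y$ corresponding to $r$ by adjunction.
\item A \emph{stable category} is an idempotent complete stable $\infty$-category, linear
over complexes of graded vector spaces. We write $\RH$ for the graded complex of morphisms
and $\EXT^n$ for its cohomology. The subcategory \emph{generated} by some objects is their
closure under cones, summands and both shifts.
\ee
\end{convention}

\section{Preliminaries}\label{sec:pre}

\subsection{Quiver Hecke algebras}
We follow the notation of \cite[\S7]{Aff}. Except in Section~\ref{sec:inf}, the Cartan
matrix $(\mathsf c_{i,j})_{i,j\in I}$ is of finite type. Set $q_i=q^{(\al_i,\al_i)/2}$,
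$P_i=R(\al_i)=\kk[x]$, $L(i)=P_i/x$ and $L(\nu)=L(\nu_1)\circ\cdots\circ L(\nu_n)$. Write
$\Res_{\gamma,*}M=e(\gamma,*)M$, $E_i=\Res_{\al_i,*}$ and $E_i^*=\Res_{*,\al_i}$. The sets
$\W(M)$ and $\W^*(M)$ consist of those $\gamma$ with $\Res_{\gamma,*}M\ne0$ and
$\Res_{*,\gamma}M\neq0$, respectively. We use the following facts.

\begin{enumerate}[{\rm(H1)}]
\item Every simple module is absolutely simple, and is a submodule of some $L(\nu)$ and a
quotient of some $L(\nu')$. The ring $K(R\gmod)$ is the lattice $A_\Z\subset U_q^-(\g)$
dual to the divided power lattice under Lusztig's form, with $[L(i)]=(1-q_i^2)f_i$
(\cite{KL}).
\item $R(\beta)$ has finite global dimension (\cite{Kato,Mc,BKM}). As it is finite over
its center, $\B_0:=\Db(R\gmod)$ is the category of perfect complexes with
finite-dimensional cohomology. Koszul complexes on central elements then show that $\B_0$
is generated by the $L(\nu)$.
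\item $\Res_{\al,*}(U\circ W)$ has a natural Mackey filtration whose layer of index
$\gamma$ is induced from $\Res_{\gamma,*}U\boxtimes\Res_{\al-\gamma,*}W$ (\cite{KL}). The
layer $\gamma=\al$ is a submodule. The layer $\gamma=0$ is a quotient
\begin{equation}\label{eq:top}
\Res_{\al,*}(U\circ W)\twoheadrightarrow q^{(\al,\wt U)}\,U\circ\Res_{\al,*}W.
\end{equation}
This map sends $\tau_w(u\boxtimes v)$ to $u\boxtimes v$, where $w$ moves the strands of
$U$ across the first $\operatorname{ht}\al$ strands of $W$.
\item $\HOM(N,V\circ W)\simeq\HOM(\Res N,W\boxtimes V)$, the counit being the case
$\al=-\wt W$ of \eqref{eq:top} (\cite[Theorem 2.2]{LV}). Both functors are exact, so the
same holds for $\RH$.
\end{enumerate}

\subsection{Bosonic extensions}
The $\Q(q^{1/2})$-algebra $\hA$ has generators $f_{i,p}$ ($i\in I$, $p\in\Z$). They
satisfy the quantum Serre relations for each $p$, and
\begin{equation}\label{eq:boson}
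f_{j,p'}f_{i,p}=q^{(-1)^{p-p'+1}(\al_i,\al_j)}f_{i,p}f_{j,p'}
+\delta_{i,j}\delta_{p,p'+1}(1-q_i^2)\qquad(p>p').
\end{equation}
Set $\kappa_i=q_i^{-1/2}(1-q_i^2)$, and embed $U_q^-(\g)$ by
$f_i\mapsto\kappa_i^{-1}f_{i,0}$. By \cite{Br}, the formulas
\[
\mathbf T_i(f_{i,p})=f_{i,p+1},\qquad
\mathbf T_i(f_{j,p})=\kappa_i^{\mathsf c_{i,j}}\sum_{r+s=-\mathsf c_{i,j}}
(-q_i)^sf_{i,p}^{(r)}f_{j,p}f_{i,p}^{(s)}\quad(j\ne i)
\]
define automorphisms which satisfy the braid relations, and $\mathbf T_i$ restricts to
Lusztig's isomorphism $\ker e_i'\to\ker e_i^*$ between subalgebras of $U_q^-(\g)$. The
formulas show that $\mathbf T_i$ commutes with the anti-automorphism
$f_{j,p}\mapsto f_{j,p+1}$, $q^{1/2}\mapsto q^{-1/2}$.

\subsection{Lax endofunctors}
Let $\B$ be a small stable monoidal category. Let $\E(\B)$ be the category of
colimit-preserving endofunctors $G$ of $\Ind\B$ endowed with a lax right module structure
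$G(X)\ot Y\to G(X\ot Y)$. It is stable and monoidal under composition. Colimits are
computed, and isomorphisms detected, on the underlying functors.

We need three formal facts. The right adjoint of a module functor is a lax module functor,
with the unit and counit being module transformations (\cite[\S7.3.2]{HA}). A left adjoint
of a lax monoidal functor is oplax monoidal (\cite{HHLN}). Finally, lax module functors are
the same as enriched functors (\cite{Heine}), so the enriched Yoneda lemma (\cite{Hinich})
gives $\RH(\id,G)\simeq\RH(\one,G(\one))$.

Identify $X\in\B$ with $X\ot-\in\E(\B)$. By the first fact it has a right dual $\D X$ in
$\E(\B)$, namely its right adjoint. By the last one,
\begin{equation}\label{eq:yoneda}
\RH_{\E(\B)}(Y\ot\D X,\,G)\simeq\RH(Y,G(X))\qquad(X,Y\in\B).
\end{equation}
Hence $\B$ is a full monoidal subcategory of $\E(\B)$, and the objects $Y\ot\D X$ are
compact generators of $\E(\B)$.

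\section{Adjoining duals}\label{sec:dual}

\subsection{The categories $\B_m$}
Starting from $\B_0$, let $\B_{m+1}\subset\E(\B_m)$ be the subcategory generated by all
products of objects of $\B_m$ and of their right duals. Every object of
$\B_\infty=\bigcup_m\B_m$ has a right dual.

We call $L_{i,p}=\D^pL(i)$ a \emph{letter} of \emph{level} $p$, and a product of letters a
\emph{word}. A word is \emph{increasing} (resp.\ \emph{decreasing}) if its levels weakly
increase (resp.\ decrease) from left to right. By (H2), $\B_m$ is generated by the words
with levels in $[0,m]$.

If $M\in\B_0$ is represented by a bounded complex of finitely generated projective
$R(\al)$-modules, then
\[ \D M=\HOM_{R(\al)}(M,\Res_{\al,*}(-))\in\E(\B_0), \]
with the lax structure given by the submodule in (H3). This formula makes sense for every
perfect $M$, and for $M=P_i$ it gives $E_i$. The object $\D(P_i/x^n)$ is the fibre of
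$x^n\colon E_i\to E_i$, and $E_i=\varinjlim_n\D(P_i/x^n)$.

Applying \eqref{eq:top} termwise, we get morphisms
\[ r^1_{M,U}\colon\D M\ot U\to U\ot\D M\qquad(U\in\B_0), \]
natural in $M$ and $U$. They are \emph{multiplicative}: we have
$r^1_{M,U\circ U'}=(U\ot r^1_{M,U'})(r^1_{M,U}\ot U')$, and similarly in $M$. This, and
the compatibility with the lax structures, can be read off on the generators
$\tau_w(u\boxtimes v)$, because a crossing of blocks of strands is the product of the
crossings of their sub-blocks.

\begin{lem}\label{lem:fibre}\hfill
\bnum
\item There is a natural triangle $E_iU\to E_i\ot U\xrightarrow{r^1}U\ot E_i$ commuting
with $x$.
\item If $M,U\in R\gmod$ and $\W^*(M)\cap\W(U)=\{0\}$, then $r^1_{M,U}$ is invertible.
\item If $M\in R(\al)\gmod$, $\al\ne0$ and $\W^*(M)\cap\W(M)=\{0,\al\}$, then the fibre of
$r^1_{M,M}$ is $\RH(M,M)\ot\one$.
\ee
\end{lem}
\begin{proof}
(i) is (H3) for $\al=\al_i$. By (H4), the functor $\RH(M,-)$ kills the layer of index
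$\gamma$ unless $\gamma\in\W^*(M)\cap\W(U)$. This gives (ii) and (iii).
\end{proof}

\subsection{Commutation of distant levels}
Fix $V=L(j)$. A morphism $\eta\colon Y\to V\ot Y'$ in a stable monoidal category is called
\emph{universal} if it induces $\RH(Y',W)\simeq\RH(Y,V\ot W)$ for all $W$. Universal
morphisms are stable under cones and colimits. If $\eta$ is universal, then so is
$\eta\ot\D Z$, by adjunction. A universal morphism of $\B_m$ remains universal in
$\E(\B_m)$, by \eqref{eq:yoneda} with $X=\one$.

Represent $U\in\B_0$ by a bounded complex of projectives, and set $U'=E_j^*U/xE_j^*U$. The
functor $E_j^*/x$ preserves projectives, so the unit of (H4) is a universal morphism
$\eta\colon U\to V\ot U'$. For an object $X$ and a morphism $r\colon X\ot V\to V\ot X$, put
\[ \eta^X=(r\ot U')\circ(X\ot\eta)\colon X\ot U\to V\ot X\ot U'. \]

\begin{lem}\label{lem:univ}
For $X=L_{i,1}$ and $r=r^1$, the morphism $\eta^X$ is universal in $\E(\B_0)$.
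\end{lem}
\begin{proof}
Since $L_{i,1}$ is the fibre of $x$ on $E_i$, we may take $X=E_i$ instead. Naturality and
multiplicativity of $r^1$ give a morphism of triangles
\[
\begin{array}{ccccc}
E_iU&\longrightarrow&E_i\ot U&\longrightarrow&U\ot E_i\\
\downarrow\rlap{$\scriptstyle\theta$}&&\downarrow\rlap{$\scriptstyle\eta^X$}&&
\downarrow\rlap{$\scriptstyle\eta\ot E_i$}\\
V\ot E_iU'&\longrightarrow&V\ot E_i\ot U'&\longrightarrow&V\ot U'\ot E_i.
\end{array}
\]
The right arrow is universal, as a colimit of the morphisms $\eta\ot\D(P_i/x^n)$.
Evaluating at $\one$, we see that $\theta$ is $E_i\eta$ followed by \eqref{eq:top}.

For a module $W$, the map $E_iE_j^*(V\circ W)\to E_iW$ induced by the counit of (H4)
coincides with the composition $E_j^*E_i(V\circ W)\to E_j^*(V\circ E_iW)\to E_iW$. Indeed,
both extract the coefficient of the longest shuffle. Hence $\theta$ corresponds under (H4)
to the canonical isomorphism $E_j^*E_iU/x\simeq E_i(E_j^*U/x)$. Therefore $\theta$ is
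universal, and so is $\eta^X$.
\end{proof}

\begin{prop}\label{prop:comm}
For $p\ge2$ there are isomorphisms $r^p_{M,U}\colon\D^pM\ot U\to U\ot\D^pM$, natural and
multiplicative in $M,U\in\B_0$, such that $r^{p}$ is the inverse of the mate of $r^{p-1}$.
Consequently, for $p>p'$ there is a morphism
\begin{equation}\label{eq:swap}
L_{i,p}\ot L_{j,p'}\to L_{j,p'}\ot L_{i,p}\quad\text{with fibre }
\begin{cases}\one\oplus\one[-1]&\text{if $(i,p)=(j,p'+1)$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{prop}
\begin{proof}
Assume that $r^1,\dots,r^m$ are given, with $m\ge1$. Then \eqref{eq:swap} holds for
$p\le m$: use Lemma~\ref{lem:fibre}\,(i) or $r^p$ when $p'=0$, and apply $\D^{p'}$ in
general. Hence $\B_m$ is generated by increasing words. In particular,
\begin{equation}\label{eq:gen}
\text{$\B_m$ is generated by the objects $U\ot\D Z$ with $U\in\B_0$, $Z\in\B_{m-1}$.}
\end{equation}

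The mate $\mu$ of $r^m$ is natural and multiplicative. By (H2), it is enough to show that
$\mu\colon V\ot\D X\to\D X\ot V$ is invertible for $V=L(j)$ and $X=L_{i,m}$.

For every $U\in\B_0$, the morphism $\eta^X$ is universal in $\E(\B_m)$. If $m=1$, this
follows from Lemma~\ref{lem:univ}. If $m\ge2$, it follows from
$\eta^X=(V\ot r^m)^{-1}\circ(\eta\ot X)\circ r^m$. Now for $W\in\B_m$, the map induced by
$\eta^X$ is the composition
\begin{align*}
\RH(X\ot U',W)&\simeq\RH(U',\D X\ot W)\simeq\RH(U,V\ot\D X\ot W)\\
&\xrightarrow{\ \mu\ }\RH(U,\D X\ot V\ot W)\simeq\RH(X\ot U,V\ot W),
\end{align*}
by the definition of the mate. So the cone $C$ of $\mu$ satisfies $\RH(U,C\ot W)=0$ for all
$U$ and $W$. Then
\[ \RH(U\ot\D Z,C(W))\simeq\RH(U,C\ot W\ot Z)=0\qquad(Z\in\B_{m-1}). \]
By \eqref{eq:gen}, we get $C(W)=0$ for all $W\in\B_m$. Thus $C=0$.
\end{proof}

\subsection{Orthogonality}

\begin{prop}\label{prop:orth}
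The functor $L_{i,m+1}\in\E(\B_m)$ vanishes at $\one$. Consequently,
\begin{equation}\label{eq:orth}
\RH(Y,\,X\ot L_{i,m+1})=0\qquad\text{for $Y\in\B_m$ and $X\in\B_{m+1}$.}
\end{equation}
\end{prop}
\begin{proof}
The consequence follows from \eqref{eq:yoneda}. We must show that
$\RH(L_{i,m}\ot Y,\one)=0$ for $Y\in\B_m$. For $m=0$, this holds by weights. For $m\ge1$,
by \eqref{eq:gen}, we must show that $\RH(L_{i,m}\ot U,Z)=0$ for $U\in\B_0$ and
$Z\in\B_{m-1}$.

If $m\ge2$, this complex is $\RH(U\ot L_{i,m},Z)\simeq\RH(U,Z\ot L_{i,m-1})$, which
vanishes by \eqref{eq:orth} for $m-2$.

Let $m=1$. We may take $Z=L(\nu)$, and repeated use of Lemma~\ref{lem:univ} reduces us to
$Z=\one$. It suffices to prove $\RH(E_i\ot U,\one)=0$. Apply $\RH(-,\one)$ to the triangle
of Lemma~\ref{lem:fibre}\,(i). The outer terms become $\RH(E_iU,\one)$ and
$\varprojlim_n\RH(U,P_i/x^n)$. Both vanish unless $\wt U=-\al_i$, so we may take $U=L(i)$.
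They are then $\kk$ and $\kk[-1]$. If the connecting map were zero, the morphism
$\one\to E_i\ot L(i)$ would have a retraction. Its value at $L(i)$ is an embedding of
$L(i)$ into $E_i(L(i)\circ L(i))\simeq\kk[x]/(x^2)$, which has none.
\end{proof}

The functor $\D^2$ on $\B_\infty$ is monoidal and fully faithful. Define the triangulated
monoidal category
\[ \B=\varinjlim\bigl(\B_\infty\xrightarrow{\D^2}\B_\infty\xrightarrow{\D^2}\cdots\bigr), \]
the limit being taken on homotopy categories. Since $\D^2$ is invertible on $\B$, the
category $\B$ is rigid. It has letters of all levels $p\in\Z$. A power of $\D^2$ moves any
finite set of objects into $\B_\infty$, so \eqref{eq:swap} and \eqref{eq:orth} hold at all
levels.

\section{The category $\hC$}\label{sec:heart}

The \emph{multiweight} of a word is $\bb=(\beta_p)_{p\in\Z}$, where $\beta_p$ is the sum of
the $\al_i$ over its letters $L_{i,p}$. We order multiweights componentwise. Let
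$\B^\uparrow_\bb$ and $\B^\downarrow_\bb$ be generated by the increasing and the decreasing
words of multiweight $\bb$, respectively. For a finite lower set $\Omega$, let $\B_\Omega$
be generated by all words with multiweight in $\Omega$. By \eqref{eq:swap}, it is generated
by the increasing ones, and also by the decreasing ones.

Set $R(\bb)=\bigotimes_pR(\beta_p)$. Put $M^{(p)}=\D^pM$ for even $p$ and
$M^{(p)}=\D^p(M^\star)$ for odd $p$, where $M^\star$ is the $\kk$-dual module. The category
$\Db(R(\bb)\gmod)$ is the tensor product of the categories $\Db(R(\beta_p)\gmod)$, so we
have an exact functor
\[
\mathsf N_\bb\colon\Db(R(\bb)\gmod)\to\B^\uparrow_\bb,\qquad
\boxtimes_pM_p\longmapsto\cdots\ot M_0^{(0)}\ot M_1^{(1)}\ot\cdots.
\]

\begin{lem}\label{lem:strata}\hfill
\bnum
\item $\mathsf N_\bb$ is an equivalence.
\item $\RH(\B^\downarrow_\bg,\B^\uparrow_\bb)=0$ if $\bg\ne\bb$.
\item $\EXT^n(w,w')=0$ for all words $w,w'$ and all $n<0$.
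\ee
\end{lem}
\begin{proof}
We may assume that all levels are non-negative. Let $Y,Y'\in\B_m$, and let $X,X'$ be words
in letters of level $m$, with multiweights $\gamma,\gamma'$ at that level. By
\eqref{eq:yoneda},
\[
\RH(Y\ot\D X,\,Y'\ot\D X')\simeq\RH(Y,Y'\ot Z),\qquad Z=(\D X'\ot X)(\one).
\]
Reorder $\D X'\ot X$ by \eqref{eq:swap} and apply Proposition~\ref{prop:orth}. This shows
that $Z$ lies in the subcategory generated by words of level $m$ and multiweight
$\gamma-\gamma'$. So $Z=0$ unless $\gamma\ge\gamma'$. If $\gamma=\gamma'$, then
$Z\simeq\RH(\one,Z)\ot\one\simeq\RH(X',X)\ot\one$, and the complex above is
$\RH(Y,Y')\ot\RH(\D X,\D X')$. Induction on $m$ gives (i).

Refine the order of $\mathsf Q_+$ to a total order, and let $\prec$ be the lexicographic
order on multiweights, read from the highest level. The same induction gives
$\RH(\B^\uparrow_\bg,\B^\uparrow_\bb)=0$ for $\bg\prec\bb$. As $\B^\downarrow_\bg$ lies in
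the subcategory generated by the $\B^\uparrow_{\bg'}$ with $\bg'\le\bg$, we get (ii) for
$\bg\prec\bb$. The functor $\D$ reverses arrows and exchanges increasing and decreasing
words, which gives (ii) for $\bb\prec\bg$.

In (iii), we may assume $w=\one$ by rigidity. The fibres in \eqref{eq:swap} lie in degrees
$\ge0$, so induction on the length and the number of inversions reduces us to an increasing
$w'$. Then (ii) applies unless $w'=\one$.
\end{proof}

\begin{thm}\label{th:heart}
The category $\B$ has a bounded t-structure given by
\begin{equation}\label{eq:t}
\begin{aligned}
\B^{\ge0}&=\{X\mid\EXT^{<0}(w,X)=0\text{ for all words }w\},\\
\B^{\le0}&=\{X\mid\EXT^{<0}(X,w)=0\text{ for all words }w\}.
\end{aligned}
\end{equation}
Its heart $\hC$ has the following properties.
\bnum
\item $\hC$ is a graded tensor category, and $R\gmod$ is a full monoidal subcategory stable
under subquotients and extensions.
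\item The simple objects are the socles of the objects $\mathsf N_\bb(S)$, with $S$ simple.
In particular, each of them embeds in a word.
\item There is an isomorphism $\hA\simeq\Q(q^{1/2})\ot_{\Z[q^{\pm1}]}K(\hC)$ sending
$f_{i,p}$ to $q_i^{-(-1)^p/2}[L_{i,p}]$.
\ee
\end{thm}
\begin{proof}
Let $\bb$ be maximal in $\Omega$, and set $\Omega'=\Omega\setminus\{\bb\}$. By
Lemma~\ref{lem:strata}, the subcategory $\B_{\Omega'}\subset\B_\Omega$ is admissible, with
left orthogonal $\B^\downarrow_\bb$ and right orthogonal $\B^\uparrow_\bb$. We obtain a
recollement with quotient $\Db(R(\bb)\gmod)$ and $j_*=\mathsf N_\bb$. By \eqref{eq:swap},
$j_!j^*$ sends an increasing word of multiweight $\bb$ to its decreasing rearrangement.

Glue the standard t-structures inductively (\cite[\S1.4]{BBD}). We get a bounded
t-structure on $\B_\Omega$. Its heart has finite length, and the simple objects are the
intermediate extensions of simple modules. By (H1), $X\ge0$ if and only if
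$\EXT^{<0}(w,X)=0$ for all decreasing $w$, and $X\le0$ if and only if $\EXT^{<0}(X,w)=0$
for all increasing $w$. Words with multiweight outside $\Omega$ impose no condition, by
Lemma~\ref{lem:strata}\,(ii). So these t-structures are compatible and define one on $\B$.
By Lemma~\ref{lem:strata}\,(iii), all words lie in the heart, and \eqref{eq:t} follows.
The gluing also shows that
\begin{equation}\label{eq:devis}
\text{$\B^{\ge0}$ is the extension closure of the $\mathsf N_\bb(S)[-n]$, with $S$ simple
and $n\ge0$.}
\end{equation}

By \eqref{eq:t}, $\D^{\pm1}$ exchanges $\B^{\ge0}$ and $\B^{\le0}$, and tensoring with a
word is t-exact. For $X,Y\in\B^{\ge0}$, we therefore have
\[ \EXT^{<0}(w,X\ot Y)=\EXT^{<0}(\D^{-1}X\ot w,Y)=0. \]
Thus $\B^{\ge0}$ is stable under $\ot$, and by duality so is $\B^{\le0}$. Now (i) follows,
since $\B_0$ is a union of categories $\B_\Omega$. The object $\mathsf N_\bb(S)$ lies in
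the heart, so its socle is the intermediate extension of $S$. This gives (ii).

The recollements give $K(\hC)=\bigoplus_\bb K(R(\bb)\gmod)$. Lemma~\ref{lem:fibre}\,(i),
with the shift in \eqref{eq:top}, gives
\begin{equation}\label{eq:K}
[L_{i,1}][L_{j,0}]=q^{-(\al_i,\al_j)}[L_{j,0}][L_{i,1}]+\delta_{i,j}(1-q_i^{-2}).
\end{equation}
Taking a mate preserves the degree of a morphism, and taking an inverse changes its sign.
Hence Proposition~\ref{prop:comm} and $\D$ give all the relations \eqref{eq:boson}. The
Serre relations hold by (H1). The resulting map is bijective, because $\hA$ is spanned by
the increasing products of its copies of $U_q^-(\g)$.
\end{proof}

Setting $\wt L_{i,p}=(-1)^{p+1}\al_i$, we see from \eqref{eq:swap} and
Lemma~\ref{lem:strata}\,(ii) that $\hC$ is a direct sum of subcategories indexed by the
root lattice $\mathsf Q$.

\begin{lem}\label{lem:simple}
Let $M$ and $U$ be simple $R$-modules.
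\bnum
\item The objects $\D^pM\ot U$ and $U\ot\D^pM$ are simple if $p\ge2$, or if $p=1$ and
$\W^*(M)\cap\W(U)=\{0\}$.
\item If $M$ is as in Lemma~\ref{lem:fibre}\,{\rm(iii)} and has an affinization, then
$\D M\ot M$ and $M\ot\D M$ have length two. Moreover, the kernel and the cokernel of
$r^1_{M,M}$ are isomorphic to $\one$.
\ee
\end{lem}
\begin{proof}
We have $\D^pM\ot U\in\B^\downarrow_\bb$ and $U\ot\D^pM=\mathsf N_\bb(S)$ for some $\bb$
and some simple $S$. The quotient of $\mathsf N_\bb(S)$ by its socle lies in lower strata,
so it receives no non-zero morphism from $\D^pM\ot U$. Hence the image of $r^p_{M,U}$ is
simple or zero. This proves (i), where $r^p_{M,U}$ is invertible.

In (ii), the fibre $\RH(M,M)\ot\one$ is concentrated in degrees $0$ and $1$. The
affinization gives an exact sequence $0\to\mathsf M\to\mathsf M\to M\to0$ with $\mathsf M$
perfect, so $\RH(M,M)$ has Euler characteristic zero. Thus the kernel and the cokernel are
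$\one$. The image is non-zero, since $\one\notin\B^\downarrow_\bb$.
\end{proof}

\section{The universal property}\label{sec:univ}

\subsection{Bosonic functors}
Let $\xi_i\in\EXT^1(L(i),L(i))$ be the class of $P_i/x^2$.

\begin{df}\label{def:bos}
Let $\T$ be a tensor category, let $F\colon R\gmod\to\T$ be a faithful exact monoidal
functor, and set $K_i=F(L(i))$. We call $F$ \emph{bosonic} if
\bna
\item $K_j\ot\D^pK_i$ and $\D^pK_i\ot K_j$ are simple for $p\ge1$ and $(j,p)\ne(i,1)$,
\item $K_i\ot\D K_i$ and $\D K_i\ot K_i$ have length two,
\item $F(\xi_i)$ is not of the form $K_i\ot\zeta$ with $\zeta\in\EXT^1(\one,\one)$.
\ee
\end{df}

The inclusion $R\gmod\subset\hC$ is bosonic by Lemma~\ref{lem:simple}.

\begin{thm}\label{th:univ}\hfill
\bnum
\item A bosonic functor $F$ extends to an exact monoidal functor $\hF\colon\hC\to\T$.
\item Assume that $\T$ is graded, that $\EXT^1(\one,\one)=0$, and that for all $T\in\T$
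and $i\in I$
\begin{equation}\label{eq:far}
\HOM(T,\D^NK_i)=\EXT^1(T,\D^NK_i)=0\qquad\text{for }N\gg0.
\end{equation}
Then $\hF$ is fully faithful, and its essential image is stable under extensions. It is an
equivalence if every simple object of $\T$ embeds in some $\hF(X)$.
\item Two exact monoidal functors $\hC\to\T$ are monoidally isomorphic if their
restrictions to $R\gmod$ are.
\ee
\end{thm}
\begin{proof}
(i) Let $F_0\colon\B_0\to\Db(\T)$ be the derived functor of $F$. Suppose that it has been
extended to an exact monoidal functor $F_m\colon\B_m\to\Db(\T)$. Pass to ind-objects, and
let $F_m^R$ be the right adjoint. The functor
\[
\Gamma\colon\Ind\Db(\T)\to\E(\B_m),\qquad T\mapsto F_m^R\bigl(T\ot F_m(-)\bigr)
\]
is lax monoidal. By \eqref{eq:yoneda},
$\RH(Y\ot\D X,\Gamma T)\simeq\RH(F_mY\ot\D F_mX,T)$. So $\Gamma$ has a left adjoint $\tF$,
with $\tF(Y\ot\D X)=F_mY\ot\D F_mX$. It has an oplax structure
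\[ \gamma_{G,H}\colon\tF(G\ot H)\to\tF G\ot\tF H. \]

A morphism $\tF G\to T$ is a transformation $F_m\circ G\to T\ot F_m$ of lax module
functors, and $\gamma$ is given by pasting the universal transformations. For $G=X\in\B_m$,
the universal transformation is the monoidal structure of $F_m$. For $G=\D X$, it is
obtained from that of $X$ by passing to right adjoints. Hence $\gamma_{Y,Y'}$,
$\gamma_{Y,\D X}$ and $\gamma_{\D X,\D X'}$ are invertible, and $\gamma$ is compatible with
$\ev$ and $\coev$. In particular, if $\mu$ is the mate of a morphism
$r\colon X\ot Y\to Y\ot X$ of $\B_m$, then
\begin{equation}\label{eq:mate}
\gamma_{\D X,Y}\circ\tF(\mu)=(\text{the mate of }F_m(r))\circ\gamma_{Y,\D X}.
\end{equation}

We claim that $\gamma_{a,b}$ is invertible for all letters $a,b$ of $\B_{m+1}$. Only the
case $a=L_{i,m+1}$, $b=L_{j,0}$ remains.

Suppose first that $(j,m)\ne(i,0)$. There is a morphism
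$r\colon L_{i,m}\ot b\to b\ot L_{i,m}$ with invertible mate: take $r^m$ if $m\ge1$, and the
morphism with mate $(r^1)^{-1}$ if $m=0$. We have $F_m(r)\neq0$. If $m=0$, this is because
$F$ is faithful. If $(j,m)=(i,1)$, it is because $F_m(r)$ has kernel $\one$ and its source
has length two. In the other cases $r$ is invertible. By (a), the mate of $F_m(r)$ is then
invertible, and \eqref{eq:mate} proves the claim.

Suppose next that $m=0$ and $j=i$. Write $L=L(i)$, $K=K_i$ and $\gamma=\gamma_{\D L,L}$.
Lemma~\ref{lem:simple}\,(ii) gives a triangle
$\one\xrightarrow{\coev}\D L\ot L\to\ker(\ev_L)$. Applying $\tF$, we get a triangle
\[ \one\to\tF(\D L\ot L)\to\ker(\ev_K). \]
So $\gamma$ induces a morphism $\ker(\ev_K)\to\operatorname{coker}(\coev_K)$, and both
objects are simple by (b). If this morphism is non-zero, then $\gamma$ is invertible.
Otherwise $\gamma$ factors through $\coev_K$, and hence so does
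\[
(\D K\ot F\xi_i)\circ\coev_K=\gamma[1]\circ\tF\bigl((\D L\ot\xi_i)\circ\coev_L\bigr).
\]
This means that $F\xi_i=K\ot\zeta$ for some $\zeta$, contrary to (c). The claim is proved.

Now consider the iterated structure morphism $\gamma_w$ of a word $w$ in $\B_{m+1}$. It is
invertible if $w$ is increasing. Otherwise write $w=u\ot a\ot b\ot v$, with $a$ of higher
level than $b$. The morphism $\gamma_{u,G,v}$ is exact in $G$. By the claim and by
induction on the length and the number of inversions, it is invertible for $G=b\ot a$ and
$G=\one$. By \eqref{eq:swap}, it is invertible for $G=a\ot b$, and then $\gamma_w$ is
invertible by the claim. Therefore $F_{m+1}:=\tF|_{\B_{m+1}}$ is monoidal.

The union of the $F_m$ commutes with $\D^2$, which is invertible on $\Db(\T)$. So it
extends to a triangulated monoidal functor $\hF\colon\B\to\Db(\T)$. This functor sends
$\mathsf N_\bb(S)$ into $\T$, and is left t-exact by \eqref{eq:devis}. It commutes with
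$\D$, and hence is t-exact.

\smallskip\noindent
(ii) Call $X\in\B$ \emph{good} if $\EXT^n(\one,X)\to\EXT^n(\one,\hF X)$ is bijective for
$n\le1$ and injective for $n=2$. Good objects are stable under extensions and under $[-1]$,
and $\one$ is good.

Let $w\ot L_{i,p}$ be an increasing word. By rigidity and \eqref{eq:swap},
\[
\RH(\one,\hF w\ot\D^pK_i)\simeq\RH(\one,\D^{p+2}K_i\ot\hF w)
\simeq\RH(\one,\hF w\ot\D^{p+2}K_i).
\]
Iterating and using \eqref{eq:far} with $T=\D^{-1}\hF w$, we see that this complex has no
cohomology in degrees $\le1$. Let $\bb\ne0$. Every simple $R(\bb)$-module $S$ embeds in a
module whose image under $\mathsf N_\bb$ is such a word. It follows first that
$\HOM(\one,\hF\mathsf N_\bb(M))=0$ for all modules $M$, and then that
$\EXT^1(\one,\hF\mathsf N_\bb(S))=0$. Since $\RH(\one,\mathsf N_\bb(S))=0$, the object
$\mathsf N_\bb(S)$ is good.

By \eqref{eq:devis}, all objects of $\hC$ are good. By rigidity, $\hF$ is bijective on all
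$\HOM$ and $\EXT^1$, which is the first assertion. Under the last hypothesis, every simple
object of $\T$ is also a quotient of some $\hF(X')$, by duality. It is then the image of a
morphism $\hF(X')\to\hF(X)$, and so lies in the essential image.

\smallskip\noindent
(iii) Let $G_1,G_2$ be the two functors. The pairs $(X,\phi)$, with $X\in\hC$ and
$\phi\colon G_1X\xrightarrow{\sim}G_2X$, form a tensor category $\mathcal G$. The forgetful
functor $\pi\colon\mathcal G\to\hC$ is faithful, exact and monoidal, and
$G_1\pi\simeq G_2\pi$. The given isomorphism lifts the inclusion of $R\gmod$ to
$F\colon R\gmod\to\mathcal G$. This lift is bosonic. Indeed, (a), (c) and the upper bound
in (b) follow by applying $\pi$, while $\ev$ and $\coev$ give the lower bound. The proof of
(ii) applies to $\pi\hF$, with \eqref{eq:far} supplied by \eqref{eq:orth}. So $\pi\hF$ is
an equivalence, and $G_1\pi\hF\simeq G_2\pi\hF$ gives $G_1\simeq G_2$.
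\end{proof}

\subsection{Forgetting the grading}\label{ss:un}
Extend the scalars of $\B_\infty$ from graded to ungraded complexes of vector spaces, and
invert $\D^2$. The resulting category is generated by the words, with the same complexes
$\RH$ and their grading forgotten. Section~\ref{sec:heart} applies to it, with
finite-dimensional ungraded modules on which the $x_k$ act nilpotently in place of graded
modules. Let $\uC$ be the heart. The functor $\mathrm{For}\colon\hC\to\uC$ is exact and
monoidal and identifies $\EXT^n$ with $\Ext^n$ for $n=0,1$. It preserves intermediate
extensions, and hence simple objects.

If $q=\id$ on $\T$, the functor $\B\to\Db(\T)$ constructed above factors through this
extension of scalars. So Theorem~\ref{th:univ} holds, with the same proof, for $\uC$ and
such $\T$. In (ii) one assumes $\operatorname{End}(\one)=\kk$ and reads $\Ext$ for $\EXT$.

For a monoidal autoequivalence $G$ of $\hC$, the restriction of $\mathrm{For}\circ G$ to
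$R\gmod$ is bosonic. It therefore defines a functor $G^{\mathrm{un}}$ on $\uC$. By (iii),
$G^{\mathrm{un}}\circ\mathrm{For}\simeq\mathrm{For}\circ G$, and
$G\mapsto G^{\mathrm{un}}$ respects composition up to isomorphism. In particular,
$G^{\mathrm{un}}$ is an equivalence.

\section{Reflection functors}\label{sec:refl}

\subsection{Schur--Weyl datum}
Recall from \cite[\S4]{Aff} that an \emph{affine object} $(\hK,z)$ is a $\kk[z]$-flat,
$z$-adically complete pro-object such that $\hK/z\hK$ has finite length. Let
$(\hK_j,z_j)_{j\in I}$ be affine objects in $\hC$ with $\deg z_j=(\al_j,\al_j)$. Let
$\rho_{j,k}\colon\hK_j\ot\hK_k\to\hK_k\ot\hK_j$ commute with the two variables and satisfy:
\begin{enumerate}[{\rm(D1)}]
\item the Yang--Baxter equation holds;
\item for $j\ne k$, we have $\deg\rho_{j,k}=-(\al_j,\al_k)$ and
$\rho_{k,j}\rho_{j,k}=Q_{j,k}(z_j,z_k)$;
\item $\rho_{j,j}^2=\id$, and $\rho_{j,j}-\id$ is divisible by $z_j\ot1-1\ot z_j$.
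\end{enumerate}
Then there is an exact monoidal functor $R\gmod\to\hC$ which sends $(P_j,x)$ to
$(\hK_j,z_j)$ and the intertwiners to the $\rho_{j,k}$, and it is unique up to isomorphism
(\cite[\S7.4]{Aff}, after \cite{KKK}). This is stated there for renormalized R-matrices of
affinizations. The construction and the proofs of exactness and uniqueness use only
flatness, (D1)--(D3) and (H2).

Fix $i\in I$. As in \cite[\S10.2]{Aff}, but with the dual taken in $\hC$, set
\[
K_i=q_i\,\D L(i),\qquad
K_j=\text{the self-dual head of }L(i^{-\mathsf c_{i,j}})\circ L(j)\quad(j\ne i).
\]
For $j\ne i$, the class of $K_j$ is a dual root vector (\cite{Mc}). Therefore
\begin{equation}\label{eq:class}
[K_j]=\mathbf T_i[L(j)]\qquad\text{for all }j\in I.
\end{equation}

For $j,k\ne i$, we take the following facts about $R\gmod$ from \cite[\S10.2]{Aff}; see
in particular step (i) in the proofs of the first two propositions there. The module $K_j$
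is real, the idempotent $e(i,\dots,i,j)$ acts on it as the identity, and
$L(i)\circ K_j\simeq K_j\circ L(i)$ is simple. It has an affinization $(\hK_j,z_j)$ in
which $z_j$ is the last variable $x$ and
\begin{equation}\label{eq:chi}
Q_{i,j}(x_1,z_j)\,E_i\hK_j=0.
\end{equation}
The renormalized R-matrices $\rho_{j,k}$, suitably scaled, satisfy (D1)--(D3).

We now define the data involving $i$. Let $N_n=q_i^{1-2n}P_i/x^n$, with the inclusions
$x\colon N_n\to N_{n+1}$. Let $\hK_i$ be the pro-object $(\D N_n)_n$, with $z_i=\D(x)$. It
is an affine object with $\hK_i/z_i\hK_i=K_i$, namely the dual $\D_{\mathrm{aff}}P_i$ of
\cite{Aff} up to a shift. Let $\rho_{i,i}$ be the dual of the universal R-matrices of the
modules $N_n\circ N_n$. For $j\ne i$, let $\rho_{i,j}$ be the limit of the morphisms
$r^1_{N_n,\,\hK_j/z_j^n\hK_j}$.

\begin{prop}\label{prop:datum}
There are morphisms $\rho_{j,i}$ $(j\neq i)$ such that {\rm(D1)--(D3)} hold for all
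indices.
\end{prop}
\begin{proof}
For $U\in R\gmod$, Lemma~\ref{lem:fibre}\,(i) gives exact sequences
\[
0\to\ker(x^n|_{E_iU})\to\D N_n\ot U\to U\ot\D N_n\to E_iU/x^nE_iU\to0.
\]
The transition maps are $x$ on the kernels and the projections on the cokernels. As $x$ is
nilpotent on $E_iU$, the limit is $0\to\hK_i\ot U\to U\ot\hK_i\to E_iU\to0$, with $z_i$
acting on $E_iU$ by $x_1$. Hence $\rho_{i,j}$ is a monomorphism with cokernel $E_i\hK_j$.
By \eqref{eq:chi}, there is a unique $\rho_{j,i}$ such that
$\rho_{i,j}\rho_{j,i}=Q_{i,j}(z_i,z_j)$. Since $\rho_{i,j}$ is a monomorphism, we also have
$\rho_{j,i}\rho_{i,j}=Q_{i,j}(z_i,z_j)$. By \eqref{eq:top}, the degree of $\rho_{i,j}$ is
$(\al_i,s_i\al_j)=-(\al_i,\al_j)$. This proves (D2).

The universal R-matrix of $N_n\circ N_n$ is the involution
$u\boxtimes v\mapsto(\tau_1(x_1-x_2)+1)(v\boxtimes u)$. The kernel of $x\ot1-1\ot x$ on
$N_n\circ N_n$ is generated by its kernel on $N_n\boxtimes N_n$, which consists of
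symmetric tensors. So the R-matrix is the identity on this kernel. Dualizing gives (D3).

Let $j,k\ne i$. The Yang--Baxter equations on $\hK_i\ot\hK_j\ot\hK_k$ and
$\hK_i\ot\hK_i\ot\hK_j$ hold because $r^1_{M,U}$ is natural and multiplicative in $U$ and
in $M$, respectively. The equation on $\hK_i^{\ot3}$ is dual to the one for universal
R-matrices. The other orderings of these triples follow by (D2) and (D3), since non-zero
polynomials in the variables act on the products by monomorphisms.
\end{proof}

Let $F_i\colon R\gmod\to\hC$ be the associated exact monoidal functor.

\subsection{Equivalences and braid relations}

\begin{thm}\label{th:refl}
The functor $F_i$ extends to an exact monoidal autoequivalence $\Sr_i$ of $\hC$ which
induces $\mathbf T_i$ on $\hA$. It restricts to an equivalence
$\C_{s_iw_0}\to\C^*_{s_iw_0}$, which is the Saito reflection on simple modules.
\end{thm}
\begin{proof}
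By \eqref{eq:class}, $F_i$ induces the injective map $\mathbf T_i$ on $K(R\gmod)$. Hence it
is faithful. We check the conditions of Definition~\ref{def:bos}.

After applying $\D^{-1}$ if necessary, each pair in (a) has the form $(U,\D^pM)$, with
$U,M$ simple $R$-modules and $p\ge0$. If $p=0$, the pair is $(L(i),K_j)$ with $j\ne i$, and
both products are simple. If $p=1$, then $M=K_j$ with $j\ne i$, and $U$ is $L(i)$ or $K_k$
with $k\ne i,j$. Here $\W^*(M)\cap\W(U)=\{0\}$, because every non-zero element of
$\W^*(K_j)$ involves $\al_j$. So Lemma~\ref{lem:simple}\,(i) covers all cases with $p\ge1$.

Condition (b) follows from Lemma~\ref{lem:simple}\,(ii), applied to $L(i)$ and to $K_j$.
For (c), note that $\EXT^1(\one,\one)=0$. The extension $\hK_i/z_i^2\hK_i$ is dual to
$P_i/x^2$, so it does not split. For $j\ne i$, the extension $\hK_j/z_j^2\hK_j$ does not
split, because $z_j$ acts on it through a central element of $R$ of positive degree.
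Finally, \eqref{eq:far} follows from \eqref{eq:orth}.

By Theorem~\ref{th:univ}, $\Sr_i:=\hF_i$ exists and is fully faithful. Its essential image
is stable under duals, products and images of morphisms. It contains $L(i)$, which is a
left dual of $K_i$. For $j\ne i$, put $N=L(i^{-\mathsf c_{i,j}})$. The maps
$N\circ L(j)\twoheadrightarrow K_j\hookrightarrow L(j)\circ N$ give non-zero morphisms
\[ K_j\ot\D N\to L(j)\to\D N\ot K_j. \]
So the essential image contains $L(j)$, and then all words. By
Theorem~\ref{th:heart}\,(ii), $\Sr_i$ is an equivalence. It induces $\mathbf T_i$, by
\eqref{eq:class} and the commutation with $\D$.

A simple object lies in $\C_{s_iw_0}$ (resp.\ $\C^*_{s_iw_0}$) if and only if its class
lies in $\ker e_i'$ (resp.\ $\ker e_i^*$). Both are Serre subcategories of $\hC$, so
$\Sr_i$ maps the first onto the second. Choose a reduced expression of $w_0$ beginning with
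$s_i$. Comparing classes, we see that $\Sr_i$ sends the cuspidal modules for $s_iw_0$ to
those for $w_0$ other than $L(i)$. It preserves the heads of their ordered products, and
this characterizes the Saito reflection (see \cite[\S10.2]{Aff}).
\end{proof}

For a bicharacter $b\colon\mathsf Q\times\mathsf Q\to\kk^\times$, let $\id^b$ be the
identity functor of $\hC$ with the monoidal structure $b(\wt X,\wt Y)\,\id_{X\ot Y}$.

\begin{thm}\label{th:braid}
Let $i\neq j$, and let $m$ be the order of $s_is_j$. There are a bicharacter $b$ and an
isomorphism of monoidal functors
\[
\underbrace{\Sr_i\Sr_j\Sr_i\cdots}_{m}\;\simeq\;
\underbrace{\Sr_j\Sr_i\Sr_j\cdots}_{m}\circ\,\id^b .
\]
In particular, the two products are isomorphic as functors.
\end{thm}
\begin{proof}
Call the two products $\Phi$ and $\Psi$, and set $\Theta=\Psi^{-1}\Phi$. It acts trivially
on $K(\hC)$, so it fixes every simple object and preserves $R\gmod$. Hence
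$\Theta(P_k,x)\simeq(P_k,a_kx)$ for some $a_k\in\kk^\times$. We show that $a_k=1$. For an
alternating reduced word $u$ in $s_i,s_j$, let $\Sr_u$ be the corresponding product.

\smallskip\noindent
(i) Let $k\in\{i,j\}$. The two products are $\Sr_u\Sr_k$ and $\Sr_l\Sr_u$, where
$\ell(u)=m-1$ and $u\al_k=\al_l$. Since $\mathbf T_u(f_k)=f_l$ (\cite{Lu}), we have
$\Sr_u(P_k,x)\simeq(P_l,cx)$ for some $c\in\kk^\times$. Monoidal equivalences commute with
$\D_{\mathrm{aff}}$. So both products send $(P_k,x)$ to $\D_{\mathrm{aff}}(P_l,cx)$, and
$a_k=1$.

\smallskip\noindent
(ii) Let $k\notin\{i,j\}$. We claim that $\mathsf M=\Sr_u(P_k)$ is a $\kk[x]$-linear
quotient of $\mathsf X\circ P_k$, for a pro-object $\mathsf X$ of $R\gmod$ whose weight
does not involve $\al_k$.

Assume this for $u$, and let $s_lu>u$ with $l\in\{i,j\}$. By adjunction, we may take
$\mathsf X=E_k^*\mathsf M$. The word $s_lus_k$ is reduced, so
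$\mathbf T_u(f_k)\in\ker e'_l$ (\cite{Lu}). Thus $E_l\mathsf M=0$, and hence
$E_l\mathsf X=0$. By Theorem~\ref{th:refl}, $\Sr_l\mathsf X$ is again a pro-object of
$R\gmod$. Now $\Sr_l\mathsf M$ is a quotient of $\Sr_l\mathsf X\circ\Sr_lP_k$. By
construction, $\Sr_lP_k$ is a $\kk[x]$-linear quotient of $E_k^*(\Sr_lP_k)\circ P_k$. The
claim follows by induction.

By the claim, both $\Phi(x)$ and $\Psi(x)$ act as the central element
$\sum_\nu\sum_{\nu_r=k}x_re(\nu)$ of $R$. Any isomorphism $\Phi(P_k)\simeq\Psi(P_k)$
commutes with this element, so $a_k=1$.

\smallskip
For reasons of degree, $\Theta$ multiplies $\tau\colon P_k\circ P_l\to P_l\circ P_k$ by a
scalar $c_{k,l}$. The defining relations of $R$ and $a_k=1$ force $c_{k,k}=1$ and
$c_{k,l}c_{l,k}=1$. Every such family is of the form $b(\al_k,\al_l)/b(\al_l,\al_k)$. By
the uniqueness of Schur--Weyl functors, $\Theta\simeq\id^b$ on $R\gmod$ for a suitable $b$.
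Theorem~\ref{th:univ}\,(iii) gives $\Theta\simeq\id^b$ on $\hC$.
\end{proof}

\section{Hernandez--Leclerc categories}\label{sec:HL}

In this section, $\g$ is an arbitrary affine Kac--Moody algebra, and $\kk$ is the algebraic
closure of $\mathbb C(v)$. Let $\C^0_\g$ be the Hernandez--Leclerc category of
$U'_v(\g)$, regarded as a tensor category with $q=\id$. Let $\g_{\rm fin}$ be the
associated simply-laced Lie algebra, and let $R$ be the symmetric quiver Hecke algebra of
type $\g_{\rm fin}$.

By \cite{PBW}, $\C^0_\g$ has a \emph{complete duality datum} $\{K_i\}_{i\in I}$. The $K_i$
are real simple modules such that
\[
\mathfrak d(K_i,\D^pK_i)=\delta(p=\pm1),\qquad
\mathfrak d(K_i,\D^pK_j)=-\delta(p=0)\,\mathsf c_{i,j}\quad(i\ne j).
\]
The associated functor $F\colon R\gmod\to\C^0_\g$ is faithful, exact and monoidal. It sends
$P_i$ to the completion at $z=1$ of the affinization $(K_i)_z$. Completeness implies that
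every simple module is a quotient of a product of modules $\D^pF(M_p)$.

\begin{thm}\label{th:HL}
The functor $F$ extends to an equivalence of monoidal categories $\uC\simeq\C^0_\g$.
\end{thm}
\begin{proof}
We apply Theorem~\ref{th:univ} in the form of \S\ref{ss:un}. A product of two real simple
modules is simple if $\mathfrak d=0$, and has length two if $\mathfrak d=1$ (\cite{Mon}).
This gives (a) and (b). We have $\Ext^1(\one,\one)=0$, since the Chevalley generators
change weights.

Let $K=K_i$. Its dominant extremal weight $\lambda$ is non-zero, and $K_\lambda=\kk u$.
Take a translation in the affine Weyl group which moves the weight of $u\in K_z$. It gives
a monomial $a$ in the Chevalley generators such that $au=cz^du$ in $K_z$, with $c\ne0$ and
$d\ne0$. Then $a$ acts by a scalar on $(K\oplus K)_\lambda$, but not on
$(K_z/(z-1)^2K_z)_\lambda$. Hence $F(\xi_i)\neq0$, which is (c).

To prove \eqref{eq:far}, let $K$ be $K_i$ or $\D K_i$, and let $K_t$ ($t\in\kk^\times$) be
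its spectral shifts. An extension of $T$ by $K_t$ is given by the off-diagonal blocks of
the Chevalley generators, subject to finitely many linear equations. So
$\operatorname{Hom}(T,K_t)$ and $\Ext^1(T,K_t)$ are cohomology groups of a complex of
finite-dimensional spaces whose differentials are Laurent polynomials in $t$. Their
dimensions are therefore constant outside a finite set.

By the block decomposition of \cite{Blocks}, $K$ lies in a non-trivial block, indexed by a
root. Its shifts into different connected components of the set of spectral parameters lie
in different blocks. There are infinitely many components, and $T$ meets finitely many
blocks. So both spaces vanish for infinitely many $t$, and hence for all but finitely many.
Since $\D^2$ is the shift by an element of infinite order in $\kk^\times$, we obtain
\eqref{eq:far}.

The last hypothesis of Theorem~\ref{th:univ}\,(ii) follows from completeness, by duality.
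\end{proof}

Together with Theorems~\ref{th:refl} and \ref{th:braid}, this yields the following.

\begin{coro}\label{cor:HL}\hfill
\bnum
\item The monoidal category $\C^0_\g$ depends only on $\g_{\rm fin}$.
\item $\C^0_\g$ has exact monoidal autoequivalences $\Sr_i$ which satisfy the braid
relations as in Theorem~\ref{th:braid}. The functor $\Sr_i$ sends $K_i$ to $\D K_i$, sends
$K_j$ to the head of $K_i\ot K_j$ if $\mathsf c_{i,j}=-1$, and fixes the other $K_j$.
\ee
\end{coro}

The next statement was conjectured in \cite{Her}. It is due to Nakajima \cite{Nak} in
simply-laced types and was proved in \cite{FHOO} in type $B$; see \cite{FQ} for more recent
work.

\begin{coro}\label{cor:Her}
If $\g$ is untwisted, the $(q,t)$-character of every simple module in $\C^0_\g$ specializes
at $t=1$ to its $q$-character.
\end{coro}
\begin{proof}
Let $\g'=\g_{\rm fin}^{(1)}$, and let $F$ and $F'$ come from Q-data for $\g$ and $\g'$. By
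\cite{FHOO}, there is an isomorphism between the quantum Grothendieck rings of $\C^0_\g$
and $\C^0_{\g'}$ which matches the $(q,t)$-characters of simple modules. Its specialization
at $t=1$ sends $[\D^pF(M)]$ to $[\D^pF'(M)]$. These classes generate the Grothendieck ring.
So the specialization is induced by the equivalence $\C^0_\g\simeq\uC\simeq\C^0_{\g'}$, and
it matches the classes of simple modules. By \cite{Nak} for $\g'$, each simple
$(q,t)$-character of $\g$ specializes to the class of a simple module. The highest monomial
identifies that module.
\end{proof}

\section{Cartan matrices of infinite type}\label{sec:inf}

In this section, the Cartan matrix is symmetrizable and not of finite type. Let $(\ ,\ )$
be Lusztig's form on $U=U_q^-(\g)$.

\begin{lem}\label{lem:nonint}
$(A_\Z,A_\Z)\not\subset\Z[q^{\pm1}]$.
\end{lem}
\begin{proof}
On some subset of $I$, there is an affine Cartan matrix $(\mathsf c'_{k,l})$ with
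$\mathsf c_{k,l}\le\mathsf c'_{k,l}$ (\cite{HPR}). Let $\beta\in\mathsf Q_+$ have the
coefficients of its null root. One of them, say that of $\al_j$, equals $1$. The support of
$\beta$ is connected, and $\langle h_k,\beta\rangle\le0$ for all $k$. So $\beta$ is a root
(\cite[Theorem 5.4]{Kac}), and $(\beta,\beta)\le0$.

Let $U^1$ be the part of $U$ of degree one in $f_j$, and set $J=\sum_{i\ne j}U^1f_i$. By
the Serre relations, $U^1/J$ is the integrable highest weight module $V$, for the index set
$I\setminus\{j\}$, with highest weight $(-\mathsf c_{i,j})_{i\ne j}$. Identify $V$ with
$J^\perp=U^1\cap\bigcap_{i\ne j}\ker e_i^*$. Then $f_i$ acts by
$y\mapsto f_iy-q^{(\al_i,\wt y)}yf_i$, and its adjoint is $(1-q_i^2)^{-1}e_i'$. The Leibniz
rule shows that this adjoint is the action of $q_i^{-1}t_ie_i$ on $V$. Hence the form on
$V$ is $(1-q_j^2)^{-1}$ times the polarization of \cite{K91}.

Let $G$ be the Gram matrix of the polarization on the lower global basis in weight
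$-\beta$. Its size $d$ is the multiplicity of the root $\beta$, so $d>0$. The entries of
$G$ lie in $\Z[q]$, and $G(0)$ is the identity (\cite{K91}). Put
$2e=(\al_j,\al_j)-(\beta,\beta)$. Then $q^{-e}G$ is the matrix of the contravariant form,
which is invariant under $q\mapsto q^{-1}$ and non-degenerate at $q=1$. So $\det G$ has
degree $2ed$ and does not vanish at $1$.

The dual basis of $J^\perp$ lies in $A_\Z$, and its Gram determinant is
$D=(1-q_j^2)^d/\det G$. We have $D(0)=1$, $D(1)=0$ and $\deg D=d\,(\beta,\beta)\le0$. No
Laurent polynomial has these three properties.
\end{proof}

\begin{thm}\label{th:nogo}
There is no exact monoidal functor $F$ from $R\gmod$ to a graded tensor category $\T$ such
that the classes of $F(L(j))$ and $\D F(L(i))$ satisfy \eqref{eq:K}.
\end{thm}
\begin{proof}
Suppose that $F$ exists. Define $\Z[q^{\pm1}]$-linear maps
$\psi_0,\psi_1\colon A_\Z\to K(\T)$ by $\psi_0[M]=[FM]$ and $\psi_1[M]=[\D F(M^\star)]$.
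They are multiplicative, the second up to powers of $q$. For homogeneous $x$ and $y$,
iterating \eqref{eq:K} gives the commutation rule of the $q$-boson algebra:
\[
\psi_1(x)\psi_0(y)=\sum\pm q^{\bullet}\,(x_{(2)}^*,y_{(1)})\,\psi_0(y_{(2)})\,\psi_1(x_{(1)})
\quad\text{in }\Q(q)\ot K(\T).
\]
Here $\sum x_{(1)}\ot x_{(2)}\in A_\Z\ot A_\Z$ is the coproduct, $*$ is the anti-involution
fixing the $f_i$, and the factors $\pm q^\bullet$ depend only on weights.

Take the graded multiplicity of $\one$ on both sides. It is a Laurent polynomial for every
element of $K(\T)$. Let $x$ and $y$ have the same weight. By induction on the height, every
term other than $\pm q^\bullet(x^*,y)$ contributes a Laurent polynomial. Hence
$(x^*,y)\in\Z[q^{\pm1}]$. Since $*$ preserves $A_\Z$, this contradicts
Lemma~\ref{lem:nonint}.
\end{proof}

\section{Examples}\label{sec:ex}

We write $\langle ij\rangle$ for the head of $L(i)\circ L(j)$.

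\subsection{$A_2$}
The functor $\Sr_1$ sends
\[
L(1)\mapsto\D L(1),\qquad L(2)\mapsto\langle12\rangle,\qquad\langle21\rangle\mapsto L(2).
\]
It sends $\langle12\rangle$ to the simple head of $\D L(1)\ot\langle12\rangle$. In
contrast, the functor of \cite[\S11]{Aff} sends $\langle12\rangle$ to zero.

\subsection{Quantum affine algebras}
By Corollary~\ref{cor:HL}, the categories $\C^0_\g$ are monoidally equivalent within each
of the following groups:
\begin{gather*}
\{A_{2n}^{(1)},A_{2n}^{(2)}\},\qquad\{A_{2n-1}^{(1)},A_{2n-1}^{(2)},B_n^{(1)}\},\qquad
\{D_{n+1}^{(1)},D_{n+1}^{(2)},C_n^{(1)}\},\\
\{E_6^{(1)},E_6^{(2)},F_4^{(1)}\},\qquad\{D_4^{(1)},D_4^{(3)},G_2^{(1)}\}.
\end{gather*}

\subsection{$A_1^{(1)}$}
For the quiver Hecke algebra of this type, the obstruction of Section~\ref{sec:inf} already
appears in height two:
$([\langle01\rangle],[\langle01\rangle])=(1-q^2)/(1+q^2)$.

\begin{thebibliography}{99}

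\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers},
Ast\'erisque \textbf{100} (1982).

\bibitem{Bez} R. Bezrukavnikov, \emph{Quasi-exceptional sets and equivariant coherent
sheaves on the nilpotent cone}, Represent. Theory \textbf{7} (2003).

\bibitem{BKM} J. Brundan, A. Kleshchev and P. J. McNamara, \emph{Homological properties of
finite-type Khovanov--Lauda--Rouquier algebras}, Duke Math. J. \textbf{163} (2014).

\bibitem{FHOO} R. Fujita, D. Hernandez, S.-j. Oh and H. Oya, \emph{Isomorphisms among
quantum Grothendieck rings and propagation of positivity}, J. Reine Angew. Math.
\textbf{785} (2022).

\bibitem{FQ} R. Fujita and F. Qin, \emph{Freezing operators in representation theory of
quantum loop algebras}, arXiv:2601.00687.

\bibitem{HPR} D. Happel, U. Preiser and C. M. Ringel, \emph{Vinberg's characterization of
Dynkin diagrams using subadditive functions with application to DTr-periodic modules},
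Lecture Notes in Math. \textbf{832}, Springer, 1980.

\bibitem{HHLN} R. Haugseng, F. Hebestreit, S. Linskens and J. Nuiten, \emph{Lax monoidal
adjunctions, two-variable fibrations and the calculus of mates}, Proc. Lond. Math. Soc.
\textbf{127} (2023).

\bibitem{Heine} H. Heine, \emph{An equivalence between enriched $\infty$-categories and
$\infty$-categories with weak action}, Adv. Math. \textbf{417} (2023).

\bibitem{Her} D. Hernandez, \emph{Algebraic approach to $q,t$-characters}, Adv. Math.
\textbf{187} (2004).

\bibitem{HL} D. Hernandez and B. Leclerc, \emph{Quantum Grothendieck rings and derived Hall
algebras}, J. Reine Angew. Math. \textbf{701} (2015).

\bibitem{Hinich} V. Hinich, \emph{Yoneda lemma for enriched $\infty$-categories}, Adv.
Math. \textbf{367} (2020).

\bibitem{Kac} V. Kac, \emph{Infinite Dimensional Lie Algebras}, 3rd ed., Cambridge
University Press, 1990.

\bibitem{KKK} S.-J. Kang, M. Kashiwara and M. Kim, \emph{Symmetric quiver Hecke algebras
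and R-matrices of quantum affine algebras}, Invent. Math. \textbf{211} (2018).

\bibitem{K91} M. Kashiwara, \emph{On crystal bases of the $q$-analogue of universal
enveloping algebras}, Duke Math. J. \textbf{63} (1991).

\bibitem{Mon} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Monoidal categorification
and quantum affine algebras}, Compos. Math. \textbf{156} (2020).

\bibitem{TN} \bysame, \emph{Braid group action on the module category of quantum affine
algebras}, arXiv:2004.04939.

\bibitem{Blocks} \bysame, \emph{Simply laced root systems arising from quantum affine
algebras}, Compos. Math. \textbf{158} (2022).

\bibitem{PBW} \bysame, \emph{PBW theory for quantum affine algebras}, J. Eur. Math. Soc.
\textbf{26} (2024), arXiv:2011.14253.

\bibitem{Aff} \bysame, \emph{Affinizations, R-matrices and reflection functors}, Adv. Math.
\textbf{443} (2024).

\bibitem{Br} \bysame, \emph{Braid symmetries on bosonic extensions}, arXiv:2408.07312.

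\bibitem{Refl} \bysame, \emph{Reflection functors on quiver Hecke algebras},
arXiv:2506.12681.

\bibitem{Kato} S. Kato, \emph{Poincar\'e--Birkhoff--Witt bases and
Khovanov--Lauda--Rouquier algebras}, Duke Math. J. \textbf{163} (2014).

\bibitem{KL} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification of
quantum groups I, II}, Represent. Theory \textbf{13} (2009); Trans. Amer. Math. Soc.
\textbf{363} (2011).

\bibitem{LV} A. Lauda and M. Vazirani, \emph{Crystals from categorified quantum groups},
Adv. Math. \textbf{228} (2011).

\bibitem{HA} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Lu} G. Lusztig, \emph{Introduction to Quantum Groups}, Birkh\"auser, 1993.

\bibitem{Mc} P. J. McNamara, \emph{Finite dimensional representations of
Khovanov--Lauda--Rouquier algebras I: Finite type}, J. Reine Angew. Math. \textbf{707}
(2015).

\bibitem{Mu} H. Murata, \emph{A diagrammatic approach to reflection functors},
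arXiv:2506.17070.

\bibitem{Nak} H. Nakajima, \emph{Quiver varieties and $t$-analogs of $q$-characters of
quantum affine algebras}, Ann. of Math. \textbf{160} (2004).

\bibitem{Naoi} K. Naoi, \emph{Equivalence between module categories over quiver Hecke
algebras and Hernandez--Leclerc's categories in general types}, Adv. Math. \textbf{389}
(2021).

\bibitem{PS} C. Pastro and R. Street, \emph{Doubles for monoidal categories}, Theory Appl.
Categ. \textbf{21} (2008).

\bibitem{Qu} S. Qunell, \emph{Categorification of quantum boson algebras},
arXiv:2509.12163.

\bibitem{Rou} R. Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.

\end{thebibliography}
\end{document}
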